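\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\Cdim}{Confdim}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Carpet groups of nearly maximal conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every cocompact Kleinian group has Sierpi\'nski carpet subgroups with conformal dimension arbitrarily close to $2$. For complements of totally geodesic surfaces in congruence covers, we compute the conformal dimension to first order.
\end{abstract}

\maketitle

\section{Introduction}

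Our subject is the conformal dimension of limit sets. By a \textit{carpet group} we mean a convex cocompact Kleinian group whose limit set is a Sierpi\'nski carpet. The basic examples are the fundamental groups of compact hyperbolic 3-manifolds with non-empty, totally geodesic boundary. The conformal dimension of a carpet group is greater than $1$, by a theorem of Mackay \cite{Mac}, and less than $2$, by a theorem of Sullivan \cite{Su}. Bourdon and Kleiner \cite{BK2} showed that the first bound cannot be improved. The second bound has a special significance: Ha\"{\i}ssinsky \cite{H} proved that a hyperbolic group with carpet boundary and conformal dimension less than $2$ is virtually Kleinian.

One would therefore like to know whether there is a gap below $2$. To our knowledge, this has remained open. There is no such gap for carpet Julia sets \cite{HP}, and cubulated hyperbolic groups have no gap in the growth rates of their quasiconvex subgroups \cite{LW}. However, rapid growth says little about conformal dimension. A quasi-Fuchsian limit set may have Hausdorff dimension close to $2$, while its conformal dimension is always $1$.

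We shall show that there is no gap, even among the subgroups of a single lattice. The reason is that widely separated holes in the plane behave like the insulating grains of a dilute composite material. This also allows us, in some cases, to find the conformal dimension asymptotically.

We first fix our terms. The (Ahlfors regular) \textit{conformal dimension} $\Cdim Z$ of a compact metric space $Z$ is the infimum of the numbers $Q$ such that $Z$ is quasisymmetric to an Ahlfors $Q$-regular space. We write $\Lambda(H)$ for the limit set of a Kleinian group $H$. If $H$ is convex cocompact, then $\Cdim\Lambda(H)$ is a quasi-isometry invariant of $H$. We write $\lambda_1(M)$ for the first positive eigenvalue of the Laplacian of a closed manifold $M$.

\begin{thm}\label{main}
Let $M=\Hy/\Gamma$ be a closed hyperbolic 3-manifold. Then there are carpet groups $H_i\subset\Gamma$ with $\Cdim\Lambda(H_i)\to 2$.
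\end{thm}

\begin{thm}\label{sharp}
Let $M_i$ be closed, orientable hyperbolic 3-manifolds, with injectivity radius and $\lambda_1$ bounded away from zero. Let $S_i\subset M_i$ be a non-empty, closed, embedded, totally geodesic surface, possibly disconnected, whose lifts to $\Hy$ are pairwise at least $R_i$ apart. Suppose that $R_i\to\infty$ and $\log\vol(M_i)=O(R_i)$. If $H_i$ is the fundamental group of a component of $M_i-S_i$, then
$$\Cdim\Lambda(H_i)=2-(1+o(1))\,\frac{\area(S_i)}{\vol(M_i)}.$$
\end{thm}

\begin{cor}\label{spectrum}
There is a cocompact Kleinian group $\Gamma$ with the following property. Given $\epsilon>0$, for every sufficiently small $\alpha>0$ there is a carpet group $H\subset\Gamma$ with
$$2-(1+\epsilon)\alpha<\Cdim\Lambda(H)<2-(1-\epsilon)\alpha.$$
\end{cor}

\noindent
\textit{Remarks:}

\noindent
1. Theorem \ref{main} has no analogue in quaternionic hyperbolic $n$-space, $n\geq2$. There the sphere at infinity has conformal dimension $4n+2$ \cite{P}, and a convex cocompact group which is not a lattice has a limit set of dimension at most $4n$ \cite{Co}.

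\noindent
2. Corollary \ref{spectrum} falls short of showing that the conformal dimensions of carpet groups are dense in some interval. We leave that question open.

\bigskip
\noindent
\textbf{Outline of proof}

The carpet groups are obtained by cutting a finite cover of $M$ along a quasi-Fuchsian surface with a wide collar. The holes in the limit set are then far apart, relative to their sizes. We alter a linear function near each hole in turn, by composing with a radial map. Lemmas \ref{weights} and \ref{distortion} show that, to first order, the effects on the energy add up independently. If the radial maps collapse the holes, the level curves of the resulting function give a lower bound for the conformal dimension (Lemma \ref{lower}). If they expand the holes, we get a matching upper bound (Lemma \ref{upper}). The last two sections verify these criteria, using subgroup separability for Theorem \ref{main} and exponential mixing for Theorem \ref{sharp}.

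The radial maps come from Rayleigh's computation of the conductivity of a plane with circular obstacles \cite{R}. Lower bounds by families of curves are due to Pansu \cite{P}, and curves are bent around the holes of a carpet in \cite{MTW}.

\section{General facts about conformal dimension}\label{general}

A homeomorphism from $(Z,d)$ to $(Z,d')$ is \textit{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $d(x,y)\leq t\,d(x,z)$ implies $d'(x,y)\leq\eta(t)\,d'(x,z)$. A compact metric space is \textit{Ahlfors $Q$-regular} if it has a measure giving each ball of radius $r$, up to the diameter, mass comparable to $r^Q$. If $H$ is non-elementary and convex cocompact, and $\Lambda(H)\neq S^2$, then $\Lambda(H)$ is Ahlfors regular of dimension less than $2$ \cite{Su}.

We identify $S^2$ with $\C\cup\{\infty\}$ and $\Hy$ with $\C\times(0,\infty)$. An \textit{$n$-square} is a closed dyadic square of side $2^{-n}$, and $|E|$ denotes the area of $E\subset\C$. For compact $\Lambda\subset\C$ and $d>0$, let $M_p(d,n)$ be the infimum of $\sum_P\rho(P)^p$ over non-negative functions $\rho$ on the $n$-squares meeting $\Lambda$, subject to
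$$\sum_{P\cap\gamma\neq\emptyset}\rho(P)\geq1\quad\text{for each curve $\gamma\subset\Lambda$ of diameter at least $d$.}$$
We shall use the following theorem, which holds for all connected, locally connected, approximately self-similar spaces. See \cite{Ca}, and also \cite{BK1}.

\begin{thm}[Keith--Kleiner, Carrasco Piaggio]\label{KK}
Let $\Lambda\subset\C$ be the limit set of a carpet group, and let $p>1$. If $\lim_{n}M_p(d,n)=0$ for every $d>0$, then $\Cdim\Lambda\leq p$.
\end{thm}

The rest of this section concerns families $\D$ of closed round discs in $\C$, with radii at most $1$. The discs are allowed to overlap. A disc $D$ has center $a_D$ and radius $r_D$, and $tD$ is the concentric disc of radius $tr_D$. The \textit{level} of $D$ is the integer $k\geq0$ with $2^{-k-1}<r_D\leq2^{-k}$, and $\D_k$ is the set of discs of level $k$ in $\D$.

\begin{dfn}
The family $\D$ is \textit{$\Delta$-sparse} if all distinct $D,D'\in\D$ satisfy
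$$\max(|a_D-a_{D'}|,\,r_D,\,r_{D'})\geq\Delta\sqrt{r_Dr_{D'}}.$$
\end{dfn}

\begin{lem}\label{tops}
If the points $(a_D,r_D)\in\Hy$ are pairwise at least $R-4\geq 0$ apart, then $\D$ is $\Delta$-sparse, where $\Delta=e^{R/2}/20$.
\end{lem}

\begin{proof}
The hyperbolic cosine of the distance from $(a,r)$ to $(a',r')$ is $(|a-a'|^2+r^2+r'^2)/2rr'$. So $\max(|a-a'|,r,r')^2\geq\frac13e^{R-4}rr'$.
\end{proof}

\begin{lem}\label{sparse}
Fix $T\geq1$, and let $\D$ be $\Delta$-sparse, with $\Delta$ large compared to $T$. With constants depending only on $T$, the following hold.

(i) The centers of the discs in $\D_k$ are at least $2^{-k-1}\Delta$ apart. In particular, the discs $3TD$, for $D\in\D_k$, are disjoint.

(ii) If $D'$ has lower level than $D$, and $TD'$ meets $TD$, then $r_D/r_{D'}=O(\Delta^{-2})$. For fixed $D$, the sum of $r_D/r_{D'}$ over all such $D'$ is also $O(\Delta^{-2})$.

(iii) If $D'$ has level less than $k$, then the discs of $\D_k$ centered in $TD'$ have total area $O(\Delta^{-2})|D'|$.
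\end{lem}

\begin{proof}
For two discs of level $k$, the maximum in the definition exceeds $2^{-k-1}\Delta>2^{-k}$, so it is the distance between the centers. This gives (i).

In (ii), the maximum is at most $2Tr_{D'}$, so $r_D\leq4T^2\Delta^{-2}r_{D'}$. Also $3TD'\supset TD$, so by (i) there is at most one such $D'$ on each level. The sum is thus bounded by a geometric series.

If there are any discs as in (iii), then $2^{-k}\Delta\leq r_{D'}$, by (ii). By (i) there are then $O((2^kr_{D'}/\Delta)^2)$ of them, each of area at most $4^{-k}\pi$.
\end{proof}

\section{Dilute families: energy estimates}\label{energy}

We now consider sequences of families, indexed by $i$. The index is suppressed, and $o(1)$ denotes a quantity which tends to $0$ as $i\to\infty$, uniformly over all levels, discs and points. For $P\subset\C$, let $A_k(P)$ be the sum of the areas of the discs of $\D_k$ centered in $P$. In this notation, dyadic squares are taken half-open.

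\begin{dfn}\label{dilute}
Suppose that $\D$ is $\Delta$-sparse, and that we are given integers $m$ and numbers $\phi>0$, with
$$\Delta\to\infty,\qquad \log_2\Delta\leq m\leq\Delta,\qquad\phi=O(\Delta^{-2}).$$
We say that $\D$ is \textit{dilute, with density $\phi$}, if
$$A_k(P)=(1+o(1))\,\phi\,|P|$$
for all $k\geq2m$ and all $(k-m)$-squares $P$. If only the upper bound is assumed, we say that $\D$ is \textit{dilute, with density at most $\phi$}.
\end{dfn}

\subsection{Products of weights}

Our first aim is to integrate a product with one factor for each disc.

\begin{lem}\label{weights}
Fix $T,K\geq1$ and $\kappa\in\mathbb{R}$. Let $\D$ be dilute, with density at most $\phi$ if $\kappa\geq0$, and with density $\phi$ if $\kappa<0$. For each $D\in\D$, let $G_D>0$ be a function equal to $1$ outside $TD$, such that $|\log G_D|\leq K$, the function $\log G_D$ is $(K/r_D)$-Lipschitz, and
$$\int_{\C}(G_D-1)\leq\kappa|D|.$$
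Let $k_1\geq2m$, and put
$$V_k(z)=e^{-|z|}\prod_{k_1\leq l<k}\ \prod_{D\in\D_l}G_D(z),\qquad I_k=\int_{\C}V_k.$$
Then $I_{k+1}\leq(1+(\kappa+o(1))\phi)\,I_k$ for all $k\geq k_1$.
\end{lem}

\begin{proof}
Constants here depend only on $T$ and $K$. By Lemma \ref{sparse}(i), the function $\log V_l$ is $O(2^l)$-Lipschitz. By Lemma \ref{sparse}(ii), if $l\geq k_1$ and $D\in\D_l$, then $V_l=(1+o(1))V_l(a_D)$ on $TD$. Put
$$\Sigma_l=\sum_{D\in\D_l}|D|\,V_l(a_D)$$
for $l\geq k_1$, and $\Sigma_l=0$ otherwise. Since $V_{l+1}-V_l=\sum_{D\in\D_l}V_l\,(G_D-1)$ for $l\geq k_1$, we have
\begin{gather}
|V_{l+1}-V_l|\leq C\sum_{D\in\D_l}V_l(a_D)\,1_{TD},\label{step}\\
|I_{l+1}-I_l|\leq C\,\Sigma_l,\qquad I_{l+1}-I_l\leq(\kappa+o(1))\,\Sigma_l.\label{stepI}
\end{gather}
So the lemma will follow from the next statement.

\medskip
\noindent
\textit{Claim:} For $k\geq k_1$ we have $\Sigma_k\leq(1+o(1))\phi I_k$, with equality if $\D$ has density $\phi$.

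\medskip
\noindent
\textit{Proof of claim:} We may assume inductively that $\Sigma_l\leq2\phi I_l$ for $l<k$. Let $j=k-2m$. Since $m\phi\to0$, it follows from \eqref{stepI} that $I_l=(1+o(1))I_k$ for $j\leq l\leq k$.

On a $(k-m)$-square, $\log V_j$ varies by $O(2^{-m})$. Summing over these squares $P$, we get
$$\Sigma':=\sum_{D\in\D_k}|D|\,V_j(a_D)=(1+o(1))\sum_P\frac{A_k(P)}{|P|}\int_PV_j\leq(1+o(1))\,\phi I_k,$$
with equality if $\D$ has density $\phi$. Next, write $V_k-V_j$ as a telescoping sum, and apply \eqref{step} and Lemma \ref{sparse}(iii):
$$|\Sigma_k-\Sigma'|\leq C\Delta^{-2}\sum_{l=j}^{k-1}\Sigma_l=O(m\Delta^{-2})\,\phi I_k=o(1)\,\phi I_k.$$
These errors do not depend on $k$. So $\Sigma_k\leq2\phi I_k$ for large $i$, the induction continues, and the claim follows.
\end{proof}

\subsection{Distortion of the radial maps}\label{maps}

Fix $T>2$, and a smooth map $\Phi:\C\to\C$ which takes the disc $|z|\leq T/2$ into itself and is the identity outside it. Fix $\tau\in(0,1)$, and a smooth function $0\leq\beta\leq1$ which is $1$ for $|z|\leq T/2$ and $0$ for $|z|\geq T$. For a unit vector $\xi$, let
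$$F_\xi(z)=|d\Phi(z)^{\mathsf T}\xi|+\tau\beta(z).$$
This function is Lipschitz, is at least $\tau$, and equals $1$ for $|z|\geq T$.

Let $\D$ be dilute. Define $\Phi_k:\C\to\C$ to be $a_D+r_D\Phi((z-a_D)/r_D)$ on $TD$, for each $D\in\D_k$, and the identity elsewhere. Given a starting level $k_1\geq0$, and a linear function $\ell:\C\to\mathbb{R}$ with $|\nabla\ell|=1$, put
$$f_k=\ell\circ\Phi_{k_1}\circ\cdots\circ\Phi_{k-1}.$$
Adding up the displacements gives
\begin{equation}\label{move}
|f_k-\ell|\leq4T\,\sup\{r_D: D\in\D_l,\ l\geq k_1\}.
\end{equation}

\begin{lem}\label{distortion}
For large $i$, there are unit vectors $\xi_D$ such that, for all $k\geq k_1$,
$$|\nabla f_k(z)|\leq W_k(z):=\prod_{k_1\leq l<k}\ \prod_{D\in\D_l}F_{\xi_D}\!\left(\frac{z-a_D}{r_D}\right).$$
\end{lem}

\begin{proof}
Let $\sigma_k(z)$ be the sum of $1/r_D$ over the discs $D$ in this product for which $z\in TD$. Let $B=(1+2\|d^2\Phi\|_\infty)/\tau$. We prove the inequality by induction on $k$, together with
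$$\|d^2f_k\|\leq B\,W_k\,\sigma_k.$$
Both are clear for $k=k_1$. Outside the discs $\frac T2D$, for $D\in\D_k$, we have $f_{k+1}=f_k$, $W_{k+1}\geq W_k$ and $\sigma_{k+1}\geq\sigma_k$. So we need only consider one disc $E=\frac T2D$, which $\Phi_k$ takes into itself.

Let $w=W_k(a_D)$. By Lemma \ref{sparse}(ii), on $E$ we have $W_k=(1+o(1))w$ and $\sigma_k=o(1)/r_D$. By the bound on second derivatives, $\nabla f_k$ differs from $\nabla f_k(a_D)$ by $o(1)w$ on $E$. Choose $\xi_D$ so that $\nabla f_k(a_D)$ is a multiple of it. For $z\in E$ and $\zeta=(z-a_D)/r_D$, the chain rule gives
\begin{align*}
|\nabla f_{k+1}(z)|&\leq w\,\big(|d\Phi(\zeta)^{\mathsf T}\xi_D|+o(1)\big),\\
\|d^2f_{k+1}(z)\|&\leq w\,\big(\|d^2\Phi\|_\infty+o(1)\big)/r_D.
\end{align*}
On the other hand,
$$W_{k+1}(z)=(1+o(1))\,w\,\big(|d\Phi(\zeta)^{\mathsf T}\xi_D|+\tau\big),\qquad\sigma_{k+1}(z)\geq1/r_D.$$
Both inequalities follow, for all $i$ beyond a bound which does not depend on $k$.
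\end{proof}

Since $\log W_n$ is $O(2^n)$-Lipschitz, every $n$-square $P$ satisfies
\begin{equation}\label{osc}
\osc_Pf_n\leq C\,2^{-n}\inf_PW_n,
\end{equation}
where $\osc$ denotes the maximum minus the minimum.

\subsection{The two models}

\begin{lem}\label{models}
Given $\epsilon>0$, there are two choices of $T,\Phi,\tau$ as above, with the following properties for all unit vectors $\xi$ and all $s$ sufficiently near $2$.

(+) For the first choice, $\Phi=0$ on a neighborhood of the closed unit disc, and $\int(F_\xi^s-1)\leq(2+\epsilon)\pi$.

(--) For the second choice, there is a smooth function $0<\chi\leq1$, equal to $1$ for $|z|\geq1$, such that $\int(F_\xi^s\chi-1)\leq-(2-\epsilon)\pi$.
\end{lem}

\begin{proof}
Let $L$ be large, and let $\Phi(te^{i\theta})=g(t)e^{i\theta}$, where
$$g(t)=\frac{t\mp t^{-1}}{1\mp L^{-2}}\quad\text{for }1\leq t\leq L,$$
$g(t)=g(1)\,t$ for $t\leq1$, and $g(t)=t$ for $t\geq L$. The upper sign is for the first choice. Then
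\begin{align*}
\int_{1<|z|<L}|d\Phi^{\mathsf T}\xi|^2&=\pi\int_1^L\Big(g'^2+\frac{g^2}{t^2}\Big)t\,dt=\pi\big[tgg'\big]_1^L\\
&=\pi L^2\,\frac{L^2\pm1}{L^2\mp1}=\pi L^2\pm2\pi+O(L^{-2}).
\end{align*}
Fix $L$ so that the error is less than $\epsilon$, and let $T=2L+2$. Round off the two corners of $g$, keeping $g'$ bounded. In the first case, do this so that $g$ vanishes slightly beyond $t=1$. In the second case, take $\chi$ radial, and very small on most of the unit disc. If these changes are slight enough, and $\tau$ and $|s-2|$ are small enough, then both inequalities hold. By rotational symmetry the integrals do not depend on $\xi$.
\end{proof}

\section{Dilute families: dimension criteria}

In this section $\Lambda$ is the limit set of a carpet group. Like $\D$, it depends on $i$.

\subsection{Collapsing the holes}

\begin{lem}[Lower criterion]\label{lower}
Let $\D$ be dilute, with density at most $\phi$, and with largest radius $o(1)$. Suppose that each component of $S^2-\Lambda$ which meets the square $\Xi=[-1,1]^2$ lies in a disc of $\D$. Then
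$$\Cdim\Lambda\geq2-(2+o(1))\,\phi/\log2.$$
\end{lem}

\begin{proof}
Fix $\epsilon>0$, and let $i$ be large. Apply Section \ref{maps} to the model (+), with $k_1=0$ and $\ell(z)=\operatorname{Im}z$. By \eqref{move}, $|f_n-\ell|<1/2$ for all $n$.

We first check that $f_n$ is constant on each disc $D$ of level $k<n$. Apply $\Phi_{n-1},\dots,\Phi_{k+1}$ in turn to a point of $D$. While the point remains in $TD$, it is moved only by discs of radius $O(\Delta^{-2})r_D$, and by at most one on each level. So it moves a total distance $o(1)r_D$, and $\Phi_k$ then sends it to $a_D$.

Let $q=2+(2+3\epsilon)\phi/\log2$, and let $p=q/(q-1)$. Apply Lemma \ref{weights}, starting at level $2m$, with $G_D$ the $q$th power of the factor belonging to $D$ in $W_n$, and with $\kappa=2+\epsilon$. The levels below $2m$ contribute a factor bounded independently of $n$. From \eqref{osc}, we get the following estimate for a sum over $n$-squares:
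\begin{equation}\label{small}
\sum_{P\subset\Xi}(\osc_Pf_n)^q\leq C\,2^{(2-q)n}\int_\Xi W_n^q\leq C'\,2^{(2-q)n}e^{(2+2\epsilon)\phi n}.
\end{equation}
This tends to $0$ as $n\to\infty$.

Suppose now that $d'$ is an Ahlfors $Q$-regular metric on $\Lambda$, quasisymmetric to the usual one, with $Q\leq p$. Let $\mathcal P$ be the set of $n$-squares in $\Xi$ which contain a point lying in no disc of level less than $n$. Such a point is either in $\Lambda$, or in a complementary component of diameter at most $2^{1-n}$. So for $P\in\mathcal P$ we may choose $z_P\in\Lambda$ within $2^{1-n}$ of $P$. Let $\rho(P)$ be the $d'$-diameter of $\Lambda\cap B(z_P,10\cdot2^{-n})$.

By quasisymmetry, $\Lambda\cap B(z_P,2^{-n})$ contains a $d'$-ball of radius comparable to $\rho(P)$. These sets have bounded overlap. So $\sum\rho(P)^Q$, and hence $\sum\rho(P)^p$, is bounded independently of $n$.

For $|t|\leq1/2$, the set $\{f_n=t\}$ separates the top of $\Xi$ from the bottom, and so contains a continuum in $\Xi$ joining the other two sides. For all but finitely many $t$, this continuum misses the discs of level less than $n$. It is then covered by squares of $\mathcal P$, among which is a chain of touching squares joining those two sides. If $P$ touches $P'$, then $d'(z_P,z_{P'})\leq\rho(P)$. For large $n$, the first and last points $z_P$ of the chain are at Euclidean distance at least $1$. Therefore
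$$\sum_{P\in\mathcal P,\ t\in f_n(P)}\rho(P)\geq c,$$
where $c>0$ does not depend on $n$ or $t$. Integrating over $t$, we find
$$c\leq\sum_{P\in\mathcal P}\rho(P)\osc_Pf_n\leq\Big(\sum\rho(P)^p\Big)^{1/p}\Big(\sum(\osc_Pf_n)^q\Big)^{1/q}.$$
This contradicts \eqref{small}. So $\Cdim\Lambda\geq p\geq2-(q-2)$, and $\epsilon$ was arbitrary.
\end{proof}

\subsection{Expanding the holes}

\begin{lem}[Upper criterion]\label{upper}
Let $\D$ be dilute, with density $\phi$. Suppose that $\Lambda\subset\C$, and that $\Lambda$ misses the interior of every disc of $\D$. Then
$$\Cdim\Lambda\leq2-(2-o(1))\,\phi/\log2.$$
\end{lem}

\begin{proof}
Fix $\epsilon\in(0,1/2)$, let $i$ be large, and let $p=2-(2-3\epsilon)\phi/\log2$. Given $d>0$, choose $k_1\geq2m$ with $4T2^{-k_1}\leq d/10$. Apply Section \ref{maps} to the model (--), once with $\ell=\operatorname{Re}z$ and once with $\ell=\operatorname{Im}z$. Call the resulting functions $f_n^1$ and $f_n^2$. By \eqref{move}, on any curve of diameter at least $d$, one of them varies by at least $d/4$. So
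$$\rho(P)=\frac4d\,(\osc_Pf_n^1+\osc_Pf_n^2)$$
is admissible in the definition of $M_p(d,n)$.

Let $f_n$ be either function. Define $V_n$ as in Lemma \ref{weights}, using
$$G_D(z)=(F_{\xi_D}^p\chi)\big((z-a_D)/r_D\big),\qquad\kappa=-(2-\epsilon).$$
On $\Lambda$ all of the factors $\chi$ equal $1$, so that $W_n^p=e^{|z|}V_n$ there. Since $\Lambda$ is bounded and $\log V_n$ is $O(2^n)$-Lipschitz, \eqref{osc} and Lemma \ref{weights} give
$$\sum_{P\cap\Lambda\neq\emptyset}(\osc_Pf_n)^p\leq C\,2^{(2-p)n}\int_{\C}V_n\leq C'\,2^{(2-p)n}e^{-(2-2\epsilon)\phi n}.$$
This tends to $0$ as $n\to\infty$. By Theorem \ref{KK}, $\Cdim\Lambda\leq p$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Outline}

We may assume that $M$ is orientable. A \textit{wall} for $\Gamma$ is the convex hull of the limit set of a closed quasi-Fuchsian (possibly Fuchsian) surface subgroup. A \textit{wall system of separation $R>0$} is a non-empty, $\Gamma$-invariant set of walls, pairwise at least $R$ apart. A \textit{chamber} is a component of the complement of their union.

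We shall show that the stabilizer of a chamber is a carpet group, and that its holes lie in a dilute family when $R$ is large. It will then be enough to find systems of large separation for subgroups of finite index.

\subsection{The stabilizer of a chamber}

Let $U$ be a chamber, with stabilizer $H$. A wall $C$ divides $\Hy$ into two sides, which face the two Jordan domains bounded by its limit circle. Let $O(C)$ be the domain on the side away from $U$. Call $C$ \textit{adjacent} if it meets $\overline U$.

\begin{lem}\label{carpet}
$H$ is a carpet group. The components of $S^2-\Lambda(H)$ are the domains $O(C)$, for adjacent walls $C$.
\end{lem}

\begin{proof}
Let $Y$ be the union of $U$ and the adjacent walls. It is obtained from $\Hy$ by removing the far side of each adjacent wall. Since walls are convex, a geodesic which passes from $Y$ to the far side of a wall can never return. Hence $Y$ is convex, and it accumulates on exactly the complement of the domains $O(C)$.

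The walls form a locally finite family, and $\Gamma$ is cocompact. So $H$ acts cocompactly on $\overline U$, and there are finitely many $H$-orbits of adjacent walls. A subgroup of index at most $2$ in the stabilizer of such a wall lies in $H$. Thus $Y/H$ is compact, which shows that $H$ is convex cocompact, with the stated limit set.

Two walls with a common ideal point would be at distance $0$. So the domains $O(C)$, for adjacent $C$, have disjoint closures. If $o\in U$, then each ray from $o$ to $O(C)$ meets $C$, so
\begin{equation}\label{shadow}
O(C)\text{ has visual diameter }O(e^{-d(o,C)})\text{ from }o.
\end{equation}
In particular the diameters tend to $0$. Finally, $\Lambda(H)$ is nowhere dense, being a limit set other than $S^2$. By Whyburn's characterization \cite{W}, it is a Sierpi\'nski carpet.
\end{proof}

\subsection{Enclosing the holes in discs}\label{enclose}

Choose $o\in U$ at distance $R/2$ from an adjacent wall. Then $o$ is at least $R/2$ from every wall. Take coordinates in which $o=(0,1)$. By \eqref{shadow}, when $R$ is large, each domain $O(C)$ which meets $\Xi$ has Euclidean diameter $O(e^{-R/2})$.

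\begin{lem}\label{collar}
For any sequence of wall systems with separation $R\to\infty$, the stabilizers $H$ of chambers satisfy $\Cdim\Lambda(H)\geq2-O(e^{-R})$.
\end{lem}

\begin{proof}
For each adjacent wall $C$ such that $O(C)$ meets $\Xi$, choose a disc $D$ centered on $\partial O(C)$, with radius the diameter of $O(C)$. These discs form a family $\D$.

There is a point $a'\in\partial O(C)$ with $r_D/2\leq|a'-a_D|\leq r_D$. The geodesic from $a_D$ to $a'$ lies in $C$, and its highest point is within distance $2$ of $(a_D,r_D)$. So by Lemma \ref{tops}, $\D$ is $\Delta$-sparse, with $\Delta=e^{R/2}/20$.

Let $m=\lceil\log_2\Delta\rceil$. By Lemma \ref{sparse}(i), a $(k-m)$-square contains the centers of boundedly many discs of level $k$. Thus $\D$ is dilute, with density at most a universal constant times $\Delta^{-2}$, and Lemma \ref{lower} applies.
\end{proof}

\subsection{Separating the walls in a finite cover}

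We use two deep results: $\Gamma$ contains a closed quasi-Fuchsian surface subgroup $G$ \cite{KM}, and every finitely generated subgroup of $\Gamma$ is an intersection of subgroups of finite index \cite{A}. The next argument goes back to Scott \cite{Sc}. We follow the version for wide collars given, for curves in surfaces, by Masters \cite[Section 5]{Ma}.

\begin{lem}\label{separate}
For every $R>0$, some subgroup of finite index in $\Gamma$ has a wall system of separation $R$.
\end{lem}

\begin{proof}
Let $C$ be the convex hull of $\Lambda(G)$. Since $C/G$ is compact, the elements $\gamma\in\Gamma-G$ with $d(C,\gamma C)<R$ lie in finitely many double cosets $G\gamma_jG$. Choose a subgroup $\Gamma'\supset G$ of finite index which contains no $\gamma_j$. Then $\Gamma'$ misses these double cosets, and the $\Gamma'$-orbit of $C$ is the required system.
\end{proof}

Theorem \ref{main} follows from Lemmas \ref{carpet}, \ref{collar} and \ref{separate}, together with the bound $\Cdim\Lambda(H)<2$.

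\section{Proofs of Theorem \ref{sharp} and Corollary \ref{spectrum}}

\subsection{Outline}

We again suppress the index $i$. Write $M=\Hy/\Gamma$, $v=\vol(M)$ and $\alpha=\area(S)/v$. The lifts of $S$ form a wall system $\mathcal S$ of separation $R$, and $H$ is the stabilizer of a chamber. Since $\area(S)\geq2\pi$, and the $R/2$-neighborhood of $S$ is an embedded collar,
\begin{equation}\label{alpha}
2\pi/v\leq\alpha\leq2/\sinh R.
\end{equation}
To use both criteria, we must find the exact density of the discs bounded by $\mathcal S$. We do so by the usual thickening argument, as in \cite{KMa}, keeping track of the dependence on $v$. The corollary will follow by choosing the right number of surfaces in a congruence cover.

\subsection{Counting the discs}

Let $\mathbf G=PSL_2(\C)$, and give $X=\Gamma\backslash\mathbf G$ the Haar measure of total mass $v$. Let $h(z,t)\in\mathbf G$ be the map $w\mapsto z+tw$. We need exponential mixing in the following form (see \cite{Mo}, \cite{KMa}). There are $c,C>0$, and an $L^2$ Sobolev norm $\|\cdot\|$ of fixed order, depending only on a positive lower bound for $\lambda_1(M)$, such that
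\begin{equation}\label{mix}
\left|\int_Xu_1(g\,h(0,t))\,u_2(g)\,dg-\frac1v\int_Xu_1\int_Xu_2\right|\leq Ct^c\,\|u_1\|\,\|u_2\|
\end{equation}
for smooth $u_1,u_2$ and $0<t<1$.

\begin{lem}\label{count}
In any upper half-space coordinates, let $\D$ consist of the discs of radius at most $1$ bounded by the ideal circles of planes in $\mathcal S$. Then $\D$ is dilute, with density $\phi=\frac12\alpha\log2$.
\end{lem}

\begin{proof}
The point $(a_D,r_D)$ lies on the plane belonging to $D$. So $\D$ is $\Delta$-sparse, with $\Delta=e^{R/2}/20$. By \eqref{alpha}, $\phi=O(\Delta^{-2})$.

Fix a smooth, compactly supported function $\omega$ on $\C\times(0,\infty)$, and let $\bar\omega(r)=\int_{\C}\omega(z,r)\,dz$. Define
$$u(g)=\sum\omega(a,r),$$
where the sum is over the hemispheres in $g^{-1}\mathcal S$, with center $a$ and radius $r$. This is a smooth function on $X$. The number of non-zero terms is bounded, so $u$ and each of its derivatives are bounded independently of $i$. Thus $\|u\|=O(v^{1/2})$.

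We next compute the mean $\bar u$ of $u$. Averaging the counting measure of $g^{-1}\mathcal S$ over $X$ gives a $\mathbf G$-invariant measure on the space of planes, which must have the form $c_0\,r^{-3}\,da\,dr$. Between heights $t<r$ and $t+dt$, a hemisphere of radius $r$ has hyperbolic area $2\pi r\,t^{-2}dt$. Integrating over $r>t$, and comparing with the volume form $t^{-3}\,da\,dt$, we see that the mean area per unit volume is $2\pi c_0$. It is also $\alpha$. Hence
$$\bar u=\frac{\alpha}{2\pi}\int_0^\infty\bar\omega(r)\,\frac{dr}{r^3}.$$

Let $g\in\mathbf G$, and let $\delta>0$ be small. Let $B_\delta$ be the $\delta$-neighborhood of the identity in the stabilizer of $0\in\C$. For $t<1$, the map $b\mapsto h(0,t)^{-1}b\,h(0,t)$ takes $B_\delta$ into $B_{O(\delta)}$. So
$$u(g\,h(z,1)\,b\,h(0,t))=u(g\,h(z,t))+O(\delta)\quad\text{for }b\in B_\delta.$$
Take the characteristic function of $\{g\,h(z,1)\,b: z\in[0,1]^2,\ b\in B_\delta\}$, smooth it at scale $\delta$, normalize it to have integral $1$, and sum it over $\Gamma$. Since the injectivity radius is bounded below, the result has Sobolev norm $O(\delta^{-C_1})$, with $C_1$ independent of $i$. By \eqref{mix},
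$$\int_{[0,1]^2}u(g\,h(z,t))\,dz=\bar u+O(\delta+\delta^{-C_1}v^{1/2}t^c).$$
Put $\delta=v^{-2}$ and $t=2^{-m}$, where $m=\lceil C_2\log v\rceil$. For a large constant $C_2$, independent of $\omega$, both $t$ and the error are $O(v^{-2})$, which is $o(\alpha)$. By \eqref{alpha} and the hypothesis $\log v=O(R)$, we also have $\log_2\Delta\leq m\leq\Delta$.

The integral on the left equals
$$t^2\sum_{a\in[0,1)^2}\bar\omega(r/t)+O(t),$$
where the sum is over the hemispheres of $g^{-1}\mathcal S$. The error here comes from the $O(1/t)$ hemispheres, of radius comparable to $t$, which are centered within $O(t)$ of the boundary of the square. Given a $(k-m)$-square $P$, choose $g$ to be the similarity taking $[0,1]^2$ to $P$. Let $\bar\omega$ approximate $\pi r^2\,1_{(1/2,1]}(r)$ from above, and then from below. We conclude that
$$\frac{A_k(P)}{|P|}=(1+o(1))\,\frac\alpha{2\pi}\int_{1/2}^1\frac{\pi\,dr}{r}=(1+o(1))\,\phi,$$
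uniformly in $k$, in $P$, and in the choice of coordinates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
First take the coordinates of Section \ref{enclose}. The holes of $\Lambda(H)$ which meet $\Xi$ are interiors of discs of $\D$, with radius $O(e^{-R/2})$. These discs form a dilute family with density at most $\phi$. By Lemma \ref{lower}, $\Cdim\Lambda(H)\geq2-(1+o(1))\alpha$.

Now take coordinates in which $\infty\notin\Lambda(H)$, and some point of the chamber has height greater than $1$. The chamber then lies outside every hemisphere of $\mathcal S$ of radius at most $1$. So $\Lambda(H)$ misses the interior of each disc of $\D$. By Lemma \ref{upper}, $\Cdim\Lambda(H)\leq2-(1-o(1))\alpha$.
\end{proof}

\subsection{Choosing the congruence cover}

Consider the form
$$\langle x,x\rangle=x_1^2+x_2^2+x_3^2-\sqrt2\,x_0^2.$$
For $N$ a positive power of $3$, let $\Gamma(N)$ be the principal congruence subgroup of level $N$ in the group of $\mathbb{Z}[\sqrt2]$-points of this form lying in $SO_0(3,1)$. The quotients $M_N=\Hy/\Gamma(N)$ are closed manifolds covering $M_3$. Counting matrices modulo $N$ gives $\vol(M_N)=O(N^{32})$. The numbers $\lambda_1(M_N)$ are bounded away from zero \cite{BS}, \cite{Cl}.

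Let $e$ be the unit vector in the $x_1$ direction, and let $\Pi\subset\Hy$ be the plane orthogonal to $e$.

\begin{lem}\label{cong}
Distinct $\Gamma(N)$-translates of $\Pi$ are at distance at least $R_N$, where $\cosh R_N=N^2/2-1$.
\end{lem}

\begin{proof}
Let $\gamma\in\Gamma(N)$, and let $x=\langle\gamma e,e\rangle-1\in N\mathbb{Z}[\sqrt2]$. The Galois conjugate form is positive definite. So the conjugate $x'$ of $x$ satisfies $|x'|\leq2$, and $x'=0$ only if $\gamma e=e$. If $x\neq0$, then $|xx'|\geq N^2$. Hence $|\langle\gamma e,e\rangle|\geq N^2/2-1$, and this inner product is, up to sign, the hyperbolic cosine of the distance from $\Pi$ to $\gamma\Pi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spectrum}]
Let $\Gamma=\Gamma(3)$. By Lemma \ref{cong}, $\Pi$ projects to a closed, embedded surface $S_N\subset M_N$. Let $\alpha_N=\area(S_N)/\vol(M_N)$. By \eqref{alpha},
$$cN^{-32}\leq\alpha_N\leq CN^{-2}.$$
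Given a small $\alpha>0$, let $N$ be the largest power of $3$ with $\alpha_N\geq\alpha$, and let $N'=N^{20}$. As $\alpha\to0$ we have $N\to\infty$, and
$$\alpha/\alpha_{N'}>\alpha_{3N}/\alpha_{N'}\geq c'N^8\to\infty.$$

The cover $M_{N'}\to M_N$ is regular, so the pre-image of $S_N$ has $\alpha_N/\alpha_{N'}$ components, each with the area of $S_{N'}$. Let $S$ be the union of $\lfloor\alpha/\alpha_{N'}\rfloor$ of them. Then
$$\area(S)/\vol(M_{N'})=(1+o(1))\alpha.$$
The lifts of $S$ are at least $R_N$ apart, and $\log\vol(M_{N'})=O(\log N)=O(R_N)$. So Theorem \ref{sharp} applies, and any component of $M_{N'}-S$ gives a carpet group in $\Gamma$ with conformal dimension $2-(1+o(1))\alpha$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} I. Agol, ``The virtual Haken conjecture'', with an appendix by I. Agol, D. Groves and J. Manning, \textit{Doc. Math.} \textbf{18} (2013), 1045--1087.

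\bibitem{BK1} M. Bourdon and B. Kleiner, ``Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups'', \textit{Groups Geom. Dyn.} \textbf{7} (2013), 39--107.

\bibitem{BK2} M. Bourdon and B. Kleiner, ``Some applications of $\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces'', \textit{Groups Geom. Dyn.} \textbf{9} (2015), 435--478.

\bibitem{BS} M. Burger and P. Sarnak, ``Ramanujan duals II'', \textit{Invent. Math.} \textbf{106} (1991), 1--11.

\bibitem{Ca} M. Carrasco Piaggio, ``On the conformal gauge of a compact metric space'', \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} (4) \textbf{46} (2013), 495--548.

\bibitem{Cl} L. Clozel, ``D\'emonstration de la conjecture $\tau$'', \textit{Invent. Math.} \textbf{151} (2003), 297--328.

\bibitem{Co} K. Corlette, ``Hausdorff dimensions of limit sets I'', \textit{Invent. Math.} \textbf{102} (1990), 521--541.

\bibitem{H} P. Ha\"{\i}ssinsky, ``Hyperbolic groups with planar boundaries'', \textit{Invent. Math.} \textbf{201} (2015), 239--307.

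\bibitem{HP} P. Ha\"{\i}ssinsky and K. Pilgrim, ``Quasisymmetrically inequivalent hyperbolic Julia sets'', \textit{Rev. Mat. Iberoam.} \textbf{28} (2012), 1025--1034.

\bibitem{KM} J. Kahn and V. Markovic, ``Immersing almost geodesic surfaces in a closed hyperbolic three manifold'', \textit{Ann. of Math.} (2) \textbf{175} (2012), 1127--1190.

\bibitem{KMa} D. Kleinbock and G. Margulis, ``Bounded orbits of nonquasiunipotent flows on homogeneous spaces'', \textit{Amer. Math. Soc. Transl. Ser. 2} \textbf{171} (1996), 141--172.

\bibitem{LW} J. Li and D. Wise, ``No growth-gaps for special cube complexes'', \textit{Groups Geom. Dyn.} \textbf{14} (2020), 117--135.

\bibitem{Mac} J. Mackay, ``Spaces and groups with conformal dimension greater than one'', \textit{Duke Math. J.} \textbf{153} (2010), 211--227.

\bibitem{MTW} J. Mackay, J. Tyson and K. Wildrick, ``Modulus and Poincar\'e inequalities on non-self-similar Sierpi\'nski carpets'', \textit{Geom. Funct. Anal.} \textbf{23} (2013), 985--1034.

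\bibitem{Ma} J. D. Masters, ``Thick surfaces in hyperbolic 3-manifolds'', arXiv preprint (2005).

\bibitem{Mo} C. C. Moore, ``Exponential decay of correlation coefficients for geodesic flows'', \textit{Math. Sci. Res. Inst. Publ.} \textbf{6}, Springer (1987), 163--181.

\bibitem{P} P. Pansu, ``Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative'', \textit{Ann. Acad. Sci. Fenn. Ser. A I Math.} \textbf{14} (1989), 177--212.

\bibitem{R} Lord Rayleigh, ``On the influence of obstacles arranged in rectangular order upon the properties of a medium'', \textit{Phil. Mag.} \textbf{34} (1892), 481--502.

\bibitem{Sc} G. P. Scott, ``Subgroups of surface groups are almost geometric'', \textit{J. London Math. Soc.} (2) \textbf{17} (1978), 555--565.

\bibitem{Su} D. Sullivan, ``The density at infinity of a discrete group of hyperbolic motions'', \textit{Publ. Math. IH\'ES} \textbf{50} (1979), 171--202.

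\bibitem{W} G. T. Whyburn, ``Topological characterization of the Sierpi\'nski curve'', \textit{Fund. Math.} \textbf{45} (1958), 320--324.

\end{thebibliography}

\end{document}
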